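# Linear connectivity of the boundaries of the free factor and free splitting complexes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge3$, the Gromov boundaries of the free factor complex, the free splitting complex, the cyclic splitting complex and the co-surface graph of $F_n$ are linearly connected. In particular they are path connected and locally path connected. This answers a question of Wright and two questions of Bestvina, Chaika and Hensel.

## 1. Introduction

Let $F$ be free of rank $n\ge3$. The group $\mathrm{Out}(F)$ acts on four standard hyperbolic graphs:

- the free splitting graph $FS$ [HM];
- the cyclic splitting graph $FZ$ [Ma];
- the free factor graph $FF$ [BF];
- the co-surface graph $CS$ [DT].

A metric space is *linearly connected* if there is $L$ such that any two points $\xi,\eta$ lie in a continuum (a compact connected set) of diameter at most $L\,d(\xi,\eta)$.

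### Previous results

For curve graphs of surfaces of complexity at least two, Gabai [Ga] proved that the boundary is path connected and locally path connected. Wright [Wr] strengthened this to linear connectivity.

For free groups the best result is due to Bestvina, Chaika and Hensel [BCH]; see [Mu, §1.2] for a recent account. They proved that $\partial FF$ is path connected and locally path connected **for $n\ge18$**, and deduced that $FF$, $FZ$ and $FS$ are one-ended in that range. The following questions were left open.

1. Is $\partial FF$ path connected for all $n\ge3$? [BCH, Question 1]
2. Is the set of points of $\partial FF$ that are not of surface type path connected? [BCH, Question 5, suggested by Horbez]
3. When is $\partial FF$ linearly connected? [Wr, Question 1.8]

### New results

Let $\partial_0\subset\partial FF$ be the set of points represented by free arational trees. These are exactly the points not of surface type. The space $\partial_0$ is homeomorphic to $\partial CS$ and embeds in the other three boundaries (see §6).

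**Theorem A.** *Let $n\ge3$, let $X$ be one of $FS,FZ,FF,CS$, and let $d$ be a visual metric on $\partial X$. There is $L$ such that any two distinct points $\xi,\eta\in\partial X$ are joined by a path $\gamma:[0,1]\to\partial X$ with*
$$\operatorname{diam}\gamma\le L\,d(\xi,\eta)\qquad\text{and}\qquad\gamma((0,1))\subset\partial_0 .$$
*With the same $L$, one can require that $\gamma((0,1))$ miss any prescribed compact subset of $\partial X$. Moreover, $X$ is one-ended.*

This answers all three questions. The range is sharp: in rank two the free factor graph is the Farey graph, whose boundary is totally disconnected. To my knowledge, linear connectivity is new in every rank for all four graphs, as is path connectivity of $\partial FS$, $\partial FZ$ and $\partial CS$.

The main step takes place in the boundary of Outer space.

**Theorem B.** *For $n\ge3$ there is a continuum $K$ of free arational trees, and $T_0\in K$, such that $\tau T_0\in K$ for every Nielsen transvection $\tau$ of a fixed basis.*

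### Method

We adapt the scheme that Choi and Talbott [CT] use for random quotients, which has antecedents in [Ch] and [Wr]. They follow a word path that tracks a geodesic. At each vertex they attach a "prong", chosen from a large supply so that it avoids the direction back to the basepoint. They then link consecutive prongs by translates of fixed detours, which come from the random relators.

In $\mathrm{Out}(F)$ our prongs are large products of two commuting Nielsen transvections, and our detours are translates of the continuum of Theorem B. To build this continuum we avoid countably many closed sets of trees one at a time, as in [Ga] and [BCH]. Two new ingredients make this possible in all ranks: a rank-reduction lemma (§3), and a connectivity theorem for Zariski-open conditions in $\mathrm{Out}(F)$ (§4). No result of [CT] and no connectivity theorem for surfaces is assumed.

## 2. Trees and twists

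Fix a basis $x_1,\dots,x_n$ of $F$. The elements $x_i^{\pm1}$ are called *letters*. For $w\in F$, write $|w|$ for its reduced length, $\|w\|$ for its cyclically reduced length, and $[w]\in\mathbb Z^n$ for its homology class. Let $G<\mathrm{Out}(F)$ be the preimage of $\mathrm{SL}_n(\mathbb Z)$, and write $\bar g$ for the matrix of $g\in G$.

### Trees

Let $\overline{CV}$ be compactified Outer space, the compact metrizable space of projective classes of minimal very small $F$-trees. Its boundary $\partial CV$ is closed and invariant. We normalize translation length functions by $\sum_{|w|\le2}\ell_T(w)=1$. Up to scale, $\ell_{gT}=\ell_T\circ g^{-1}$.

The characteristic sets of $x_i$ and $x_j$ in $T$ are at distance at most $\ell_T(x_ix_j)/2\le1/2$. By Helly's theorem there is therefore a point $p_T\in T$ that every letter moves by at most $2$. Put $|w|_T=d(p_T,wp_T)$.

The bounded backtracking constant of the orbit map from the Cayley tree to $T$ is at most $\sum_i|x_i|_T\le2n$ [GJLL]. So, with $C=4n$, we have $|uv|_T\ge|u|_T+|v|_T-C$ whenever $uv$ is a reduced concatenation. Applying this to powers gives, for a cyclically reduced concatenation $w=u_1\cdots u_m$,
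$$\sum_i|u_i|_T-mC\ \le\ \ell_T(w)\ \le\ \sum_i|u_i|_T. \tag{1}$$
For a letter $z$ we also have $|j|\ell_T(z)\le|z^j|_T\le|j|\ell_T(z)+2$.

For a finitely generated subgroup $B\le F$, put
$$U_B=\{T\in\overline{CV}:\ \text{for some }\varepsilon>0,\ \ \ell_T(b)\ge\varepsilon\|b\|\text{ for all }b\in B\}.$$
This is the set of trees on which $B$ acts freely and discretely. It depends only on the conjugacy class of $B$, and $gU_B=U_{gB}$.

We use Stallings graphs. A graph labelled by letters is *folded* if no two oriented edges with the same terminal vertex have the same label. A connected folded graph represents a conjugacy class of subgroups of $F$.

**Lemma 1.** *Let $\Delta$ be a finite connected folded graph representing $B$, and let $T\in U_B$. There are a neighbourhood $V$ of $T$ and $\varepsilon,c>0$ such that $|u|_{T'}\ge\varepsilon|u|-c$ for all $T'\in V$ and all labels $u$ of reduced paths in $\Delta$. In particular, $U_B$ is open.*

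*Proof.* A reduced path can lie outside the core of $\Delta$ only near its ends. A reduced path in the core extends to a cyclically reduced loop by adding boundedly many edges. So there is $r$ such that every reduced path $u$ with $|u|>2r$ becomes a cyclically reduced loop $b_u$ after deleting at most $r$ edges at each end and appending at most $r$ edges. Then $\|b_u\|\ge|u|-2r$, and $|u|_{T'}\ge\ell_{T'}(b_u)-6r$ for every $T'$.

Choose $N>2r$ so that $\ell_T(b_u)>6r+C+1$ whenever $|u|=N$. These finitely many inequalities hold on a neighbourhood $V$ of $T$. Cutting any reduced path into blocks of length $N$ gives $|u|_{T'}\ge\lfloor|u|/N\rfloor$ for $T'\in V$. Applied to powers of loops, this also shows $V\subset U_B$. ∎

A tree $T\in\partial CV$ is *arational* if $T\in U_B$ for every proper free factor $B$. By Reynolds [Re], an arational tree is either free or dual to a lamination on a surface with one boundary component. In the second case the boundary class is elliptic. In a suitable basis that class is $[a_1,a_2]\cdots[a_{n-1},a_n]$ or $a_1^2\cdots a_n^2$, so it does not lie in $[F,[F,F]]$.

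Let $\mathcal B$ be the countable family consisting of the nontrivial proper free factors and the cyclic groups $\langle w\rangle$ with $w\notin[F,[F,F]]$. Then
$$\text{every tree in }\ \partial CV\cap\bigcap_{B\in\mathcal B}U_B\ \text{ is free and arational.} \tag{2}$$

### Twists

Consider pairs of letters $\nu=(y,z)$ with $z\ne y^{\pm1}$. The *Nielsen transvection* $\tau_\nu$ sends $y$ to $yz^{-1}$ and fixes the letters other than $y^{\pm1}$. By Nielsen's theorem, the symmetric set $S=\{1\}\cup\{\tau_\nu\}$ generates $G$. The Cayley graph of $G$ has edges from $g$ to $gs$, for $s\in S$.

Call $\nu=(y,z)$ and $\nu'=(y',z')$ *adjacent*, written $\nu\sim\nu'$, if
$$y\ne y',\qquad z\ne z',\qquad z,z'\notin\{y^{\pm1},y'^{\pm1}\}.$$
We allow $y'=y^{-1}$ and $z'=z^{-1}$. Adjacent pairs give commuting transvections.

The adjacency graph is connected. Indeed, $(y,z)\sim(y^{-1},z')$ whenever $z\ne z'$, and there are at least four choices of $z$. So all pairs with first entry $y^{\pm1}$ lie in one component. Also $(x_i,x_k)\sim(x_j,x_k^{-1})$ for distinct $i,j,k$.

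Our supply of prongs is
$$W_k=\{\tau_\nu^p\tau_{\nu'}^q:\ \nu\sim\nu',\ p,q\ge0,\ \max(p,q)\ge k\}.$$
It has two useful properties.

- **(W1)** $W_k$ is connected in the Cayley graph. The part coming from one adjacent pair is connected and contains $\tau_\nu^k$ and $\tau_{\nu'}^k$, and the adjacency graph is connected.
- **(W2)** $gW_k$ meets $g\tau_\nu^jW_{k'}$, for all $g,\nu,j,k,k'$. Both contain $g\tau_\nu^p$ for large $p$.

For $\nu=(y,z)$, let $\theta_\nu(w)$ count the occurrences of $y^{\pm1}$ in the reduced cyclic word of $w$, omitting those that form the two ends of a subword $yz^jy^{-1}$. From the definition:

- **(T1)** $\theta_\nu(w)$ is at least the absolute value of the exponent sum of $y$ in $w$.
- **(T2)** If $\theta_\nu(w)=0$, then $\tau_\nu$ fixes the conjugacy class of $w$.

The next lemma is a case of the twist dynamics of Cohen and Lustig [CL].

**Lemma 2.** *Let $\nu=(y,z)\sim\nu'=(y',z')$, and let $\varphi=\tau_\nu^{-p}\tau_{\nu'}^{-q}$ with $p,q\ge0$. The reduced cyclic word of $\varphi(w)$ consists of $\theta_\nu(w)$ blocks $z^{\pm(p+O(1))}$, of $\theta_{\nu'}(w)$ blocks $z'^{\pm(q+O(1))}$, and of $O(1)$ other letters. Consequently*
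$$\ell_T(\varphi(w))=p\,\ell_T(z)\,\theta_\nu(w)+q\,\ell_T(z')\,\theta_{\nu'}(w)+O(1).$$
*The error terms depend on $w$, but not on $p$, $q$ or $T$.*

*Proof.* Call $y^{\pm1}$ and $y'^{\pm1}$ *stable letters*. Put $\alpha(y)=z^p$, $\alpha(y')=z'^q$, and $\alpha(e)=1$ for any other stable letter $e$. Let $ece'$ be a subword of the cyclic word of $w$ in which $e,e'$ are consecutive stable letters. Applying $\varphi$ replaces $c$ by
$$\alpha(e)\,c\,\alpha(e'^{-1})^{-1}.$$
If $e'=e^{-1}$, this is a conjugate of $c\ne1$. Hence stable letters never cancel.

Since $z\ne z'$, the cancellation in the displayed word is bounded in terms of $|c|$, except when $ece'$ is $yz^jy^{-1}$ or $y'z'^jy'^{-1}$. In those cases $c$ is unchanged. This gives the block structure, and the formula follows from (1). ∎

In particular $\theta_\nu(w)=\lim_{p\to\infty}\|\tau_\nu^{-p}\tau_{\nu'}^{-q}w\|/p$ for each fixed $q\ge0$. So $\theta_\nu$ is invariant under $\tau_\nu$, and under $\tau_{\nu'}$ when $\nu'\sim\nu$.

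Let $\Theta$ be the set of projective classes of the functions
$$t\theta_\nu+(1-t)\theta_{\nu'},\qquad \nu\sim\nu',\quad 0\le t\le1.$$
Lemma 2, applied to the Cayley tree, shows that $\Theta\subset\overline{CV}$. Every tree of $\Theta$ has an elliptic letter, so it lies in $\partial CV$ and is not arational. The set $\Theta$ is a continuum, because the adjacency graph is connected.

**Corollary 3.** *Let $K\subset\overline{CV}$ be compact, and suppose no letter is elliptic in any tree of $K$. Then every neighbourhood of $\Theta$ contains $W_kK$ for all large $k$.*

*Proof.* Divide the formula of Lemma 2 by $p\ell_T(z)+q\ell_T(z')$. This quantity tends to infinity with $\max(p,q)$, uniformly for $T\in K$. ∎

## 3. Twisting lowers the rank

**Lemma 4.** *Let $B$ be a free factor of rank $r+1\ge2$. Assume that*

1. *no nontrivial power of a letter is conjugate into $B$, and*
2. *no $\theta_\nu$ vanishes identically on $B$.*

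*Let $K\subset\overline{CV}$ be compact, with $K\subset U_A$ for every free factor $A$ of rank at most $r$. Then $W_kK\subset U_B$ for all large $k$.*

*Proof.* Suppose not. Then there are $\nu=(y,z)\sim\nu'=(y',z')$ and an unbounded sequence of pairs $(p,q)$ such that
$$K\not\subset U_{\varphi(B)},\qquad \varphi=\tau_\nu^{-p}\tau_{\nu'}^{-q}.$$
After passing to a subsequence and possibly exchanging $\nu$ and $\nu'$, we have $p\to\infty$, and either $q\to\infty$ or $q$ is constant.

If $q$ is constant, replace $B$ by $\tau_{\nu'}^{-q}B$. This preserves hypothesis 1 for the letter $z$ and hypothesis 2 for $\nu$. So in this case we may take $q=0$, and everything below that refers to $y'$ or $z'$ is to be omitted.

*A graph for $\varphi(B)$.* Let $\Gamma$ be the Stallings core graph of $B$, with $M$ vertices. By hypothesis 1, the vertices and the $z$-edges of $\Gamma$ form a disjoint union of segments of length less than $M$. We call these *$z$-segments*; some may be single vertices.

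Extend each $z$-segment to a bi-infinite $z$-line by attaching two new rays. Do the same for $z'$. (If $z'=z^{-1}$, these are the same lines.) The result is folded and still represents $B$.

Now slide the terminal end of each oriented edge labelled $y$ along the $z$-line, from its vertex $v$ to the vertex $v\cdot z^{-p}$. Likewise slide the terminal end of each oriented edge labelled $y'$ from $v$ to $v\cdot z'^{-q}$. The new graph represents $\varphi(B)$, since an old edge labelled $e$ is replaced by a path labelled $\varphi(e)$. It is folded, because $v\mapsto v\cdot z^{-p}$ and $v\mapsto v\cdot z'^{-q}$ are injective.

Take $p,q>2M$. The moved ends lie on the translates $I\cdot z^{-p}$ of the $z$-segments $I$ and on the translates $I'\cdot z'^{-q}$ of the $z'$-segments $I'$. Since $z\ne z'$, different translates lie in different new rays. Each translate is joined to its original segment by an arc, labelled by a power of $z$ or $z'$ and of length at least $p-M$ or $q-M$ respectively. Call these the *long arcs*. Delete the remaining parts of the rays.

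We obtain a finite connected folded graph $\Gamma_{p,q}$ representing $\varphi(B)$. Let $\Delta$ be the complement of the interiors of the long arcs. It consists of $\Gamma$ together with disjoint copies of its $z$-segments and $z'$-segments, with the moved edge ends reattached to the copies. Thus, **as a labelled graph, $\Delta$ does not depend on $(p,q)$.**

*The components of $\Delta$ have rank at most $r$.* Each component is a subgraph of $\Gamma_{p,q}$. So it represents a free factor of $\varphi(B)$, and hence of $F$. If a component had rank $r+1$, it would represent $\varphi(B)$ for all large $(p,q)$ in our sequence. By hypothesis 2 and Lemma 2, arbitrarily high powers of $z$ could then be read in $\Delta$. But the $z$-edges of $\Delta$ form segments of length less than $M$.

*The estimate.* Apply Lemma 1 to the components of $\Delta$ and to the free factors $\langle z\rangle$ and $\langle z'\rangle$. Since $K$ is compact, there are $\varepsilon,c>0$ such that
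$$|u|_T\ge\varepsilon|u|-c$$
whenever $T\in K$ and $u$ is either the label of a reduced path in $\Delta$ or a power of $z$ or $z'$.

Let $w$ label a cyclically reduced loop in $\Gamma_{p,q}$, and let $T\in K$. If the loop lies in $\Delta$, then $\ell_T(w)\ge\varepsilon\|w\|$. Otherwise it crosses long arcs $t\ge1$ times, and it is a concatenation of $2t$ words of the above kinds. By (1),
$$\ell_T(w)\ge\varepsilon\|w\|-2t(c+C).$$
We have $\|w\|\ge t\mu$, where $\mu$ is the minimal length of a long arc, and $\mu\to\infty$ along our sequence. So eventually $\ell_T(w)\ge\varepsilon\|w\|/2$ for all such $w$ and $T$. This says $K\subset U_{\varphi(B)}$, a contradiction. ∎

## 4. General position

Call $\Omega\subset G$ *generic* if it is the preimage of a nonempty Zariski-open subset of $\mathrm{SL}_n$ defined over $\mathbb Q$. The variety $\mathrm{SL}_n$ is irreducible and $\mathrm{SL}_n(\mathbb Z)$ is Zariski dense in it. So generic sets are nonempty, and translates and finite intersections of generic sets are generic. By the Noetherian property, any union of generic sets equals a finite subunion.

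A *jump* is a move from $g$ to $g\tau_\nu^j$ with $j\in\mathbb Z$. A subset of $G$ is *jump-connected* if any two of its elements are joined by a finite sequence of its elements in which consecutive terms differ by a jump.

**Proposition 5.** *Every generic set is jump-connected.*

We use two classical theorems. Write $e_{ij}(t)$ for the elementary matrices.

- **Magnus** [Mag]. The kernel of $G\to\mathrm{SL}_n(\mathbb Z)$ is generated by the maps $x_i\mapsto ax_ia^{-1}$ and $x_i\mapsto x_i[a,b]$. Here $a,b$ are basis elements other than $x_i$, and the other basis elements are fixed.
- **Tits** [Ti], **together with Mennicke** [Me]. For $n\ge3$, the subgroup generated by the $e_{ij}(m)$ contains every matrix of $\mathrm{SL}_n(\mathbb Z)$ congruent to the identity modulo $m^2$.

*Proof.* Let $\Omega$ be the preimage of the open set $O$.

**Step 1. Elements of $\Omega$ with the same matrix are joined by jumps in $\Omega$.**

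It suffices to join $g\in\Omega$ to $gc$ for each Magnus generator $c$. Fix $i$. For $u\in\langle x_j:j\ne i\rangle$, define $\lambda_u:x_i\mapsto ux_i$ and $\rho_u:x_i\mapsto x_iu$. Every $\lambda_u$ commutes with every $\rho_v$, and $\bar\lambda_u=\bar\rho_u$.

For $c=\lambda_a\rho_a^{-1}$, use the sequence
$$g,\quad g\lambda_a^t,\quad g\lambda_a^t\rho_a^{-1},\quad g\lambda_a\rho_a^{-1}.$$
It lies in $\Omega$ for all but finitely many integers $t$.

For $c=\rho_{[a,b]}$, write $c$ as a product of four factors $\rho_a^{\pm1},\rho_b^{\pm1}$, with partial products $1=c_0,\dots,c_4=c$. Put $\lambda=\lambda_a^t\lambda_b^{t'}$. Each of the conditions $g\lambda_a^t\in\Omega$ and $g\lambda c_l\in\Omega$ is Zariski open in $(t,t')$. Each can be satisfied, since the matrix involved equals $\bar g$ for some $(t,t')$. Choose integers satisfying all of them. Then
$$g,\ \ g\lambda_a^t,\ \ g\lambda c_0,\ \dots,\ g\lambda c_4=gc\lambda,\ \ gc\lambda_a^t,\ \ gc$$
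is a sequence of jumps in $\Omega$.

**Step 2. Any two points of $O(\mathbb Q)$ are joined within $O(\mathbb Q)$ by moves $m\mapsto m\,e_{ij}(t)$ with $t\in\mathbb Q$.**

Consider the following column reduction. For $i=1,\dots,n-1$ in turn, add a multiple of column $i+1$ to column $i$ to make the $(i,i)$ entry equal to $1$, and then use column $i$ to clear the rest of row $i$. The $(n,n)$ entry is now $1$, and we use column $n$ to clear the rest of row $n$.

This takes $N=n^2-1$ operations, whose coefficients are rational functions of the matrix. It is defined on a nonempty open set: for example, it is defined at the unipotent Jordan block. So there are elementary one-parameter subgroups $e_1,\dots,e_N$ and a rational map $\mathbf t=(t_1,\dots,t_N):\mathrm{SL}_n\dashrightarrow\mathbb A^N$, defined over $\mathbb Q$, with
$$h=e_1(t_1(h))\cdots e_N(t_N(h)).$$
The map $\mathbf t$ is injective on its domain and $\dim\mathrm{SL}_n=N$. Hence $\mathbf t$ is dominant.

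Let $m\in O(\mathbb Q)$. The set of $t\in\mathbb A^N$ for which all partial products $m\,e_1(t_1)\cdots e_l(t_l)$ lie in $O$ is open, and it contains $0$. By dominance, it contains $\mathbf t(m^{-1}h)$ for all $h$ in some nonempty open subset of $\mathrm{SL}_n$. So $m$ is joined to every rational point of that subset. Any two nonempty open subsets have a common rational point, which proves Step 2.

**Step 3. Any two matrices $m,m'\in O\cap\mathrm{SL}_n(\mathbb Z)$ are joined within $O$ by such moves with $t\in\mathbb Z$.**

Take a rational sequence $m=m_0,\dots,m_l=m'$ from Step 2. Choose an integer polynomial $f$ that vanishes on $\mathrm{SL}_n\setminus O$ and at none of the $m_j$. Choose a prime $p$ such that all parameters of the moves are $p$-integral and all $f(m_j)$ are $p$-adic units.

Replace each parameter by an integer congruent to it modulo $p^2$. This gives an integral sequence from $m$ to some $m''\equiv m'\pmod{p^2}$, along which $f$ is nonzero modulo $p$. By the theorem of Tits and Mennicke, we can continue from $m''$ to $m'$ by moves $e_{ij}(\pm p)$. These moves do not change $f$ modulo $p$. So the whole sequence lies in $O$.

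Integral elementary moves lift to jumps. Steps 3 and 1 therefore prove the proposition. ∎

## 5. A continuum of free arational trees

A *web* is a finite jump-connected set $P\subset G$ that contains $Sg$ for some $g\in G$. A web is *tight* if it is connected in the Cayley graph. For example, $S$ is a tight web.

Since $\tau_\nu$ fixes $\theta_\nu$, the continua $g\Theta$ and $g\tau_\nu^j\Theta$ intersect. So for every web $P$, the set $P\Theta$ is a continuum in $\partial CV$, and it contains $S\cdot T$ for some tree $T$.

Part (c) of the next lemma is our analogue of the Schottky set in [CT]. It provides one finite set of corrections that moves every tight web off a given bad set.

**Lemma 6.**

(a) *For every web $P$ and every $k$, the set $PW_k$ contains a tight web.*

(b) *If $Y$ is a tight web and $R$ is a web, then $YR$ is a web.*

(c) *For every generic $\Omega$ there is a finite set $R\subset G$ with two properties: no letter is elliptic in any tree of $R\Theta$, and $YR\cap\Omega$ contains a web for every tight web $Y$.*

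*Proof.* (a) By (W1) and (W2), $PW_k$ is connected in the Cayley graph. If $Sg\subset P$, then $Sg\tau_\nu^k\subset PW_k$. Take a finite connected subset of $PW_k$ containing $Sg\tau_\nu^k$.

(b) Let $Sg\subset R$ and $Sg'\subset Y$. If $h,hs\in Y$ with $s\in S$, then the jump-connected sets $hR$ and $hsR$ share the element $hsg$. So $YR$ is jump-connected. It contains $Sg'g$.

(c) Let $\Omega_0$ be the generic set of $g$ for which all entries of $\bar g^{-1}$ are nonzero. By (T1), no letter is elliptic in any tree of $\Omega_0\Theta$. Put
$$\Omega'=\bigcap_{s\in S}s^{-1}\Omega,\qquad\Omega_0'=\bigcap_{s\in S}s^{-1}\Omega_0 .$$
For every $h\in G$, the set $\Omega_0'\cap h^{-1}\Omega'$ is nonempty. So the generic sets $\Omega'\sigma^{-1}$, with $\sigma\in\Omega_0'$, cover $G$. By the Noetherian property, there is a finite set $\Sigma\subset\Omega_0'$ such that every $h\in G$ satisfies $h\sigma\in\Omega'$ for some $\sigma\in\Sigma$.

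Fix $(\sigma,s,\sigma')\in\Sigma\times S\times\Sigma$. For each jump sequence $J$ from $\sigma$ to $s\sigma'$ inside $\Omega_0$, the set $\{h:hJ\subset\Omega\}$ is generic. Proposition 5, applied to $\Omega_0\cap h^{-1}\Omega$, shows that these sets cover
$$\{h:\ h\sigma\in\Omega\ \text{ and }\ hs\sigma'\in\Omega\}.$$
Finitely many $J$ suffice for this. Let $R\subset\Omega_0$ be the union of these sequences, over all triples $(\sigma,s,\sigma')$.

Now let $Y\supset Sg$ be a tight web. For each $h\in Y$ choose $\sigma_h\in\Sigma$ with $h\sigma_h\in\Omega$. For all $h\in Sg$ use one and the same $\sigma$, chosen with $g\sigma\in\Omega'$. Whenever $h,hs\in Y$, join $h\sigma_h$ to $hs\sigma_{hs}$ by a jump sequence $hJ\subset hR\cap\Omega$. The union of these sequences is jump-connected and contains $Sg\sigma$, so it is a web. ∎

Call an open set $U\subset\overline{CV}$ *rich* if $P\Theta\subset U$ for some web $P$.

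**Corollary 7.** *If $U$ is rich and $\Omega$ is generic, then $P\Theta\subset U$ for some web $P\subset\Omega$.*

*Proof.* Let $P_0$ be a web with $P_0\Theta\subset U$, and take $R$ from Lemma 6(c). By Corollary 3, $P_0W_kR\Theta\subset U$ for large $k$. Choose a tight web $Y\subset P_0W_k$, and then a web $P\subset YR\cap\Omega$. ∎

### Proof of Theorem B

For $1\le r\le n-1$, consider two statements.

- **H($r$):** If $U$ is rich and $B\in\mathcal B$ has rank at most $r$, then $U\cap U_B$ is rich.
- **K($r$):** There is a continuum $K_r\subset\partial CV$ that lies in $U_B$ for all $B\in\mathcal B$ of rank at most $r$, that contains $S\cdot T_0$ for some tree $T_0$, and all of whose open neighbourhoods are rich.

By (2), statement K($n-1$) implies Theorem B. We prove both statements by induction on $r$.

**H($r$) implies K($r$).** List the members of $\mathcal B$ of rank at most $r$ as $B_1,B_2,\dots$. Start with the rich set $V_0=\overline{CV}$. Using H($r$), choose inductively webs $P_j$ and open sets $V_j$ with
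$$P_j\Theta\subset V_j\subset\overline{V_j}\subset V_{j-1}\cap U_{B_j}.$$
A subsequence of the continua $P_j\Theta$ converges in the Hausdorff topology to a continuum $K_r\subset\partial CV$. It lies in every $\overline{V_j}$, hence in every $U_{B_j}$. Each neighbourhood of $K_r$ contains some $P_j\Theta$. Finally, $P_j\Theta$ contains a set $S\cdot T_j$, and we take $T_0$ to be a limit point of the $T_j$ along the subsequence.

**H(1) holds.** Here $B=\langle w\rangle$ with $w\notin[F,[F,F]]$. The conjugacy class of $w$ determines a nonzero vector $\omega$, either in $\mathbb Z^n$ or in $[F,F]/[F,[F,F]]=\Lambda^2\mathbb Z^n$.

For $n\ge3$, neither module has a nonzero $\mathrm{SL}_n(\mathbb Z)$-invariant vector, and the conjugates of any $\bar\tau_\nu$ generate $\mathrm{SL}_n(\mathbb Z)$. Hence
$$\Omega=\{g:\ \bar g\bar\tau_\nu\bar g^{-1}\omega\ne\omega\ \text{ for all }\nu\}$$
is generic. For $g\in\Omega$, (T2) gives $\theta_\nu(g^{-1}w)>0$ for all $\nu$. So $g\Theta\subset U_B$. Corollary 7 now shows that $U\cap U_B$ is rich.

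**H($r$) and K($r$) imply H($r+1$).** Let $U$ be rich, and let $B$ be a proper free factor of rank $r+1$. Choose $b\in B$ with $[b]\ne0$. Choose a nonzero linear form $\psi$ on $\mathbb Q^n$ that vanishes on the image of $B$.

Let $\Omega$ be the generic set of $g$ for which all coordinates of $\psi\circ\bar g$ and of $\bar g^{-1}[b]$ are nonzero. For $g\in\Omega$, the factor $g^{-1}B$ satisfies both hypotheses of Lemma 4. The first holds because $\psi\circ\bar g$ vanishes on $g^{-1}B$ but on no letter. The second follows from (T1).

By Corollary 7 there is a web $P\subset\Omega$ with $P\Theta\subset U$. No letter is elliptic in a tree of $K_r$, since $r\ge1$. Apply Corollary 3 to $K_r$, and apply Lemma 4 to $K_r$ and the finitely many factors $g^{-1}B$ with $g\in P$. For large $k$ we get
$$PW_kK_r\subset U\cap U_B.$$

Choose a tight web $Y\subset PW_k$. The open set $\bigcap_{h\in Y}h^{-1}(U\cap U_B)$ contains $K_r$, so it contains $R\Theta$ for some web $R$. By Lemma 6(b), $YR$ is a web, and $YR\Theta\subset U\cap U_B$. Thus $U\cap U_B$ is rich. ∎

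## 6. Linear connectivity

### Known facts about the four graphs

A Lipschitz map between hyperbolic graphs is *alignment preserving* if it sends each geodesic into a uniform neighbourhood of a geodesic joining the images of its endpoints. The natural maps
$$FS\longrightarrow FZ\longrightarrow FF\longrightarrow CS$$
are coarsely equivariant, coarsely surjective and alignment preserving.

For $FS\to FF$ this is [KR, Theorem 1.1], and for $FF\to CS$ see [DT, §4]. Mann [Ma] verifies the criterion [KR, Proposition 2.5] for $FS\to FZ$, so geodesics of $FZ$ are uniformly Hausdorff close to images of geodesics of $FS$. The statement for $FZ\to FF$ then follows from the one for $FS\to FF$.

We use the following descriptions of the boundaries.

- **(F1)** [BR, Ha; see the summary in BCH, §2.2]. There is a continuous equivariant surjection $\pi$ from the space of arational trees onto $\partial FF$. If $\pi(T_j)\to\zeta$, then every accumulation point of $(T_j)$ in $\overline{CV}$ lies in $\pi^{-1}(\zeta)$. In particular, preimages of compact sets are compact.
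- **(F2)** [DT, Theorem 4.8]. The boundary $\partial CS$ is equivariantly homeomorphic to the subspace $\partial_0\subset\partial FF$ of classes of free arational trees.
- **(F3)** [DT, Theorem 3.2]. A coarsely surjective alignment-preserving map $X\to Y$ of hyperbolic spaces extends to a homeomorphism from a subspace of $\partial X$ onto $\partial Y$.

From now on, $X$ is one of the four graphs and $o$ is a base vertex. By (F2) and (F3), we may regard $\partial_0$, with its topology and its $G$-action, as a subspace of $\partial X$.

Extend Gromov products to $X\cup\partial X$. Choose $\delta$ so that, for $a,b,c\in X\cup\partial X$ and $x\in X$,
$$(a\cdot c)_o\ge\min\{(a\cdot b)_o,(b\cdot c)_o\}-\delta,\qquad (x\cdot a)_o+(o\cdot a)_x\ge d_X(o,x)-\delta .$$
A visual metric is a metric on $\partial X$ comparable to $e^{-\epsilon(\xi\cdot\eta)_o}$ for some $\epsilon>0$. Such a metric is complete [BS, Proposition 6.2].

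### Tracking paths and prongs

The last assertion of the next lemma plays the role of "action path-connectedness" in [CT].

**Lemma 8.** *The action of $G$ on $X$ is cobounded, and $W_0o$ is bounded. There is $E$ such that any $g,h\in G$ are joined by a Cayley path $(g_i)$ with every $g_io$ within $E$ of a geodesic $[go,ho]$.*

*Proof.* All three assertions pass from $FS$ to $X$ under the maps above. So assume $X=FS$.

There are finitely many $G$-orbits of vertices and of oriented edges, so the action is cobounded. If $(y,z)=\nu\sim\nu'$, then $\tau_\nu$ and $\tau_{\nu'}$ both fix the free splitting whose stable letter is $y$ and whose vertex group is generated by the other letters. Hence $W_0o$ is bounded.

Vertex stabilizers are finitely generated. Up to finite index they are $\mathrm{Aut}(F_m)\times\mathrm{Aut}(F_{n-m})$ or $F_{n-1}\rtimes\mathrm{Aut}(F_{n-1})$ [Le].

Let $V$ be a finite set of vertex orbit representatives containing $o$. There is a finite set $Q\subset G$ such that every neighbour of a vertex $v\in V$ has the form $aqv'$, with $a\in\mathrm{Stab}(v)$, $q\in Q$ and $v'\in V$. So the vertices of $[go,ho]$ can be written as $h_0v_0,\dots,h_mv_m$ with $v_j\in V$, where
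$$h_0=g,\qquad h_{j+1}=h_ja_jq_j,\qquad h=h_ma_m,\qquad a_j\in\mathrm{Stab}(v_j),\quad q_j\in Q.$$
Write each $a_j$ in a fixed finite generating set of $\mathrm{Stab}(v_j)$. Write each of those generators, and each element of $Q$, as a fixed word in $S$. While the resulting Cayley path reads $a_jq_j$ (or $a_m$), its orbit image stays uniformly close to $h_jv_j$. ∎

**Lemma 9 (large prongs avoid any given direction).** *Let $Z\subset\partial_0$ be compact. There is $\kappa$ with the following property. For every $c\in X\cup\partial X$ there is $k$ such that*
$$(c\cdot\zeta)_o\le\kappa\qquad\text{for all }\zeta\in W_kZ.$$
*Consequently, every compact set $D\subset\partial X$ is disjoint from $W_kZ$ for large $k$.*

*Proof.* We first claim that there is $k_0$ with
$$(\zeta\cdot h\zeta')_o\le k_0\qquad\text{for all }\zeta,\zeta'\in Z\text{ and }h\in W_{k_0}. \tag{3}$$
If not, there are $\zeta_j,\zeta_j'\in Z$ and $h_j\in W_j$ with $(\zeta_j\cdot h_j\zeta_j')_o>j$. Pass to a subsequence with $\zeta_j\to\zeta\in Z$. Then $h_j\zeta'_j\to\zeta$ in $\partial_0$, and hence in $\partial FF$.

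Choose $T_j\in\pi^{-1}(\zeta_j')$. These trees lie in the compact set $\pi^{-1}(Z)$, in which no letter is elliptic. By Corollary 3, the trees $h_jT_j$ accumulate only in $\Theta$. By (F1), they accumulate only at arational trees. Since $\Theta$ contains no arational tree, this is a contradiction. So (3) holds.

Let $\rho=\sup_{h\in W_0}d_X(o,ho)$ and $\kappa=k_0+\rho+\delta$. Suppose the lemma fails for $c$. Then there are $\nu\sim\nu'$, elements $h_j=\tau_\nu^{p_j}\tau_{\nu'}^{q_j}$ with $p_j,q_j\ge0$ and $\max(p_j,q_j)\to\infty$, and points $\zeta_j\in Z$, such that $(c\cdot h_j\zeta_j)_o>\kappa$.

Pass to a subsequence along which $p_j$ and $q_j$ are nondecreasing. The two transvections commute, so $h_1^{-1}h_j\in W_{k_0}$ for large $j$. But
$$(\zeta_1\cdot h_1^{-1}h_j\zeta_j)_o=(h_1\zeta_1\cdot h_j\zeta_j)_{h_1o}>\kappa-\delta-\rho=k_0,$$
which contradicts (3).

For the last assertion, note that $\{\zeta:(c\cdot\zeta)_o>\kappa\}$ is a neighbourhood of $c\in\partial X$. Finitely many such sets cover $D$. ∎

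**Proposition 10.** *Let $Z\subset\partial_0$ be compact, with $Z\cap sZ\ne\emptyset$ for all $s\in S$. There is $L_0$ with the following property. For any distinct $\xi,\eta\in\partial X$ and any compact $D\subset\partial X$, there is a sequence $(Z_j)_{j\in\mathbb Z}$ of $G$-translates of $Z$ such that*

1. *$Z_j\cap Z_{j+1}\ne\emptyset$ for all $j$;*
2. *$Z_j$ converges uniformly to $\xi$ as $j\to-\infty$, and to $\eta$ as $j\to+\infty$;*
3. *every $Z_j$ misses $D$ and lies in the ball of radius $L_0\,d(\xi,\eta)$ about $\xi$.*

*Proof.* Join $\xi$ to $\eta$ by a quasi-geodesic line whose constants depend only on $X$. Choose orbit points near its integer points, and connect consecutive ones using Lemma 8. We get a bi-infinite Cayley path $(g_i)$ whose orbit image stays uniformly close to the line, with $g_io\to\xi$ as $i\to-\infty$ and $g_io\to\eta$ as $i\to+\infty$.

Every point $x$ of a geodesic $[a,b]$ satisfies $(x\cdot a)_o\ge(a\cdot b)_o$. By the Morse lemma there is therefore $E'$, independent of $\xi$ and $\eta$, with
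$$(g_io\cdot\xi)_o\ge(\xi\cdot\eta)_o-E'\qquad\text{for all }i. \tag{4}$$

We now attach prongs at $g_i$. By Lemma 9 with $c=g_i^{-1}o$, we can choose $k_i$ so that $g_iW_{k_i}Z$ misses $D$ and each of its points $\zeta$ satisfies $(o\cdot\zeta)_{g_io}\le\kappa$. For such $\zeta$,
$$(g_io\cdot\zeta)_o\ge d_X(o,g_io)-\kappa-\delta. \tag{5}$$
Any Gromov product of $g_io$ based at $o$ is at most $d_X(o,g_io)$. So (5) gives
$$(\zeta\cdot\xi)_o\ge(g_io\cdot\xi)_o-\kappa-2\delta,\qquad(\zeta\cdot\eta)_o\ge(g_io\cdot\eta)_o-\kappa-2\delta .$$
Hence the sets $g_iW_{k_i}Z$ converge uniformly to $\xi$ and $\eta$ at the two ends. By (4), they all lie within $L_0\,d(\xi,\eta)$ of $\xi$, where $L_0$ does not depend on $\xi$, $\eta$ or $D$.

Finally we link the prongs. By (W2), choose $h_i\in g_iW_{k_i}\cap g_{i+1}W_{k_{i+1}}$. By (W1), join $h_{i-1}$ to $h_i$ by a finite Cayley path of positive length inside $g_iW_{k_i}$. Concatenate these paths, and let the $Z_j$ be the translates of $Z$ by the successive vertices. Consecutive translates have the form $hZ$ and $hsZ$, so they intersect. ∎

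### Proof of Theorem A

*The space $\partial_0$ is path connected.* Let $K$ be the continuum of Theorem B. Then $Z=\pi(K)\subset\partial_0$ is a continuum that meets $sZ$ for every $s\in S$. Apply Proposition 10 with $X=CS$ and $D=\emptyset$. Any two distinct points $\xi,\eta\in\partial CS$ then lie in the connected set $\{\xi,\eta\}\cup\bigcup_jZ_j$, whose diameter is at most $2L_0\,d(\xi,\eta)$.

So $\partial CS$ is connected and locally connected. It is also a complete metric space. By the Mazurkiewicz–Moore–Menger theorem, $\partial CS\cong\partial_0$ is path connected.

*The paths.* Fix $\zeta_0\in\partial_0$. Now let $Z$ be the union of finitely many paths in $\partial_0$, one from $\zeta_0$ to $s\zeta_0$ for each $s\in S$. This set is compact and path connected, and it meets each $sZ$.

Apply Proposition 10 to this $Z$, for any of the four graphs $X$ and any compact $D\subset\partial X$. Choose points $\zeta_j'\in Z_j\cap Z_{j+1}$, and join $\zeta'_{j-1}$ to $\zeta'_j$ by a path in $Z_j$. The concatenation is a continuous map $(0,1)\to\partial_0\setminus D$. By property 2, it extends continuously to $[0,1]$ with endpoints $\xi$ and $\eta$. By property 3, its diameter is at most $2L_0\,d(\xi,\eta)$.

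*One end.* Fix a ball $\beta$ about $o$, and let $r$ be a constant much larger than its radius plus $\delta$. For $\xi\in\partial X$, a geodesic between two points of $\{x\in X:(x\cdot\xi)_o\ge r\}$ misses $\beta$. So this set lies in a single component of $X\setminus\beta$.

That component is a locally constant function of $\xi$. Since $\partial X$ is connected, it is the same for all $\xi$. As in (5), every $g\in G$ admits $\zeta\in\partial X$ with $(go\cdot\zeta)_o\ge d_X(o,go)-\kappa-\delta$. By coboundedness, all points sufficiently far from $o$ lie in this one component. Hence $X$ is one-ended. ∎
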